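\documentclass{amsart}
\usepackage{amssymb}
\newcommand\R{{\mathbf R}}
\newcommand\eps{\varepsilon}
\newcommand\tO{\widetilde O}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Sharp well-posedness for logarithmically supercritical NLW]
{The sharp well-posedness threshold for logarithmically supercritical
defocusing wave equations with spherical symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the equation $\Box u=u^5\log^c(2+u^2)$ in three spatial
dimensions is globally well-posed for spherically symmetric data of finite
energy if and only if $c\le 2$. For $c\le2$, spherically symmetric weak
solutions of bounded energy are unique, conserve energy and preserve
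smoothness. For $c>2$, there are data of arbitrarily small energy with a
continuum of energy-conserving solutions. For a general slowly varying
factor $g(u)$ in place of the logarithm, well-posedness is equivalent to the
divergence of $\int^\infty du/(u\sqrt{g(u)})$.
\end{abstract}

\maketitle

\section{Introduction}

We study real, spherically symmetric solutions $u:I\times\R^3\to\R$ of
\begin{equation}\label{nlw}
\Box u=f(u),\qquad f(u):=u^5g(u),
\end{equation}
where $\Box:=-\partial_{tt}+\Delta$. Throughout, $g$ is smooth, positive,
even, nondecreasing on $[0,\infty)$, and \emph{slowly varying}:
\begin{equation}\label{slow}
ug'(u)/g(u)\to0\quad\text{as }u\to\infty .
\end{equation}
The main example is $g(u)=\log^c(2+u^2)$ with $c\geq0$. The energy is
$$E(u,u_t):=\int_{\R^3}\frac12|u_t|^2+\frac12|\nabla u|^2+F(u)\ dx,
\qquad F(u):=\int_0^u f .$$
A \emph{finite energy solution} is a spherically symmetric distributional
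solution for which $(u,u_t)$ is weakly continuous in $\dot H^1\times L^2$
and the energy is bounded on compact time intervals. No energy inequality or
spacetime bound is assumed. We call the solution \emph{strong} if $(u,u_t)$
is continuous in $\dot H^1\times L^2$ and the energy is constant. By the
compactness method of Segal \cite{segal} and Strauss \cite{strauss}, all
spherically symmetric data of finite energy have a global finite energy
solution whose energy never exceeds its initial value.

When $g=1$ the equation is energy-critical, and is globally regular and
well-posed in the energy space \cite{struwe,grillakis,gsv,ss}. Tao \cite{tao}
showed that global regularity for smooth spherically symmetric data survives
the supercritical factor $\log(2+u^2)$, and Shih \cite{shih} raised the power
of the logarithm to $4/3$. For slightly supercritical results with less
symmetry, see \cite{roy,bd,ch}. In the other direction, supercritical powers
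cause loss of regularity and failure of uniform continuity in the energy
space \cite{lebeau,cct,imm}. Smooth solutions can blow up for certain systems
\cite{tao-blowup} and, in higher dimensions, for the scalar equation
\cite{cip,swz}. Whether supercritical finite energy solutions are unique is a
question that goes back to their construction. See \cite{struwe-unique} for
weak-strong uniqueness, \cite{mp} for the critical case, and \cite{qz} for
recent work on non-uniqueness of weak solutions to semilinear wave equations.

It is natural to ask exactly how far the critical theory extends. For the
energy space with spherical symmetry we give a complete answer, in terms of
the Osgood condition
\begin{equation}\label{osgood}
\int_1^\infty\frac{du}{u\sqrt{g(u)}}=\infty .
\end{equation}

\begin{theorem}\label{main}
\textup{(i)} Suppose that \eqref{osgood} holds. Then all spherically
symmetric data of finite energy have a global finite energy solution, which
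is unique on every time interval containing $0$. This solution is strong, and
it is smooth if the data are smooth. If a sequence of data converges in
$\dot H^1\times L^2$ with convergence of the energy, then the solutions
converge in $\dot H^1\times L^2$, locally uniformly in time.

\textup{(ii)} Suppose that \eqref{osgood} fails. Then there are compactly
supported, spherically symmetric data of arbitrarily small energy which have
a continuum of distinct strong solutions on some interval $[0,t_0]$. These
solutions are locally bounded away from the point $(t,x)=(0,0)$.
\end{theorem}

\begin{corollary}
The equation $\Box u=u^5\log^c(2+u^2)$, $c\ge0$, is globally well-posed for
spherically symmetric data of finite energy if and only if $c\le2$.
\end{corollary}

Part (i) lowers the regularity in \cite{tao,shih} to the energy class,
extends the range of $c$, and gives unconditional uniqueness. Part (ii) holds
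for every $g$ that violates \eqref{osgood}, so the nonlinearity is not
designed for the purpose, and there is no forcing term. We do not prove
uniqueness without symmetry, and we make no claim about blowup from smooth
data when $c>2$.

The condition \eqref{osgood} arises as follows. At amplitude $A$ and length
scale $\lambda$, where $\lambda^2A^4g(A)=1$, equation \eqref{nlw} rescales to
approximately $\Box u=u^5$. A unit of energy for the rescaled equation costs
$\lambda A^2=g(A)^{-1/2}$ units of true energy. Thus \eqref{osgood} says that
finite energy cannot pay for a nonlinear event at every scale.

For (i) we count such events by a Morawetz estimate and then apply Osgood's
lemma, in the spirit of Yudovich's theorem for the Euler equation
\cite{yudovich}. For (ii) we build an amplifier for the quintic equation,
which takes a discrepancy between two solutions at one scale and reproduces
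it at a much larger scale. Placing one amplifier at each scale produces a
discrepancy from nothing.

Obtaining non-uniqueness from an instability that repeats across scales is
the strategy of Jia and \v Sver\'ak \cite{js} and Vishik \cite{vishik}; see
also \cite{abc}. The instability we use is parametric resonance of large
homogeneous oscillations, which appears in the work of Lebeau \cite{lebeau}.
The main difficulty is that a perturbation which has grown inside a strongly
nonlinear region might be cancelled on its way out, or might fail to excite
the next scale. We exclude the first possibility by using a Lorentz-invariant
background, for which there is an exact virial identity. We exclude the
second by sending in a weak additional wave, chosen from a finite list.

\section{Notation and Morawetz estimates}

We write $X\lesssim Y$ or $X=O(Y)$ for $|X|\le CY$, and $X\sim Y$ for
$X\lesssim Y\lesssim X$. In this section and the next, constants may depend
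on $g$, on a compact time interval, and on a bound for the energy there. Our
hypotheses give
$$uf\ge6F,\qquad F\sim u^6g,\qquad 0\le f'\lesssim u^4g,\qquad
g(\lambda u)\lesssim_\kappa\lambda^\kappa g(u)\quad(\lambda\ge1,\ \kappa>0).$$

Put $r:=|x|$ and $w:=ru$. Then
\begin{equation}\label{oned}
w_{tt}-w_{rr}=-rf(u),\qquad
E=4\pi\int_0^\infty\frac{w_t^2+w_r^2}2+r^2F(u)\ dr,
\end{equation}
and $|u|\lesssim r^{-1/2}$. Hence, for any finite energy solution,
$w_t\pm w_r$ solve transport equations with locally bounded source in
$\{r>0\}$. In that region we may therefore use the local conservation laws,
and d'Alembert's formula in either the $t$ or the $r$ direction. Set
$\gamma(r):=g(r^{-1/2})$. This function is nonincreasing, and
\begin{equation}\label{gamma}
g(u(t,r))\lesssim\gamma(r),\qquad
\gamma(r')\lesssim_\kappa(r/r')^\kappa\gamma(r)\quad(r'\le r).
\end{equation}

\begin{lemma}\label{morawetz}
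Let $u$ be a finite energy solution on a compact interval $J$, and put
$\mu(t):=\int_0^\infty rF(u)\,dr$. Then for all $\rho>0$
$$\int_J\mu\ dt+\frac1\rho\int_J\int_0^\rho w_t^2+w_r^2\ dr\,dt\lesssim1 .$$
\end{lemma}

\begin{proof}
In $\{r>0\}$ we have
$$\partial_t(w_tw_r)=\partial_r\Big(\frac{w_t^2+w_r^2}2-r^2F\Big)-r(uf-2F).$$
Multiply by $\chi:=\min(r/\rho,1)$ and integrate. Since $\chi$ vanishes
linearly at $r=0$, the errors from cutting off near the axis tend to zero by
dominated convergence. As $r\chi'\le\chi$ and $uf-2F\ge4F$, we obtain
$$-\partial_t\int\chi w_tw_r\ dr\ge
\frac1{2\rho}\int_0^\rho w_t^2+w_r^2\ dr+3\int\chi rF\ dr .$$
Integrate in time. For the bound on $\mu$, let $\rho\to0$.
\end{proof}

The next estimate is the source of the square root in \eqref{osgood}. Like
the radial endpoint Strichartz estimate of \cite{km}, it uses the
Hardy--Littlewood maximal operator, which we denote by $M$.

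\begin{proposition}\label{count}
For every global finite energy solution, the function
$$\nu(t):=\int_0^\infty g(u)u^4\,\gamma(r)^{-1/2}\ dr$$
is locally integrable.
\end{proposition}

\begin{proof}
The region $r\ge1$ contributes $O(1)$. Let $t$ range over a compact interval,
and let $J$ be its $1$-neighbourhood. By Lemma \ref{morawetz} there are
$\rho_j\to0$ such that $w_r(\cdot,\rho_j)$ converges weakly in $L^2(J)$ to
some $\psi$. Extend $\psi$ and $\mu$ by zero outside $J$. Apply d'Alembert's
formula in the $r$ direction from the line $r=\rho_j$, and let $j\to\infty$.
For $r\le1$ this gives
$$|u(t,r)|\le M\psi(t)+\frac1{2r}\int_{t-r}^{t+r}\int_0^r
r'|f(u(t',r'))|\ dr'dt' .$$
By H\"older and \eqref{gamma}, the inner integral is
$O(\mu(t')^{5/6}(r^2\gamma(r))^{1/6})$. Define $N=N(t)\ge1$ by
$$N^2:=1+\mu+(M\psi)^2+(M(\mu^{5/6}))^{6/5}.$$
The maximal theorem shows that $N^2\in L^1(J)$, and we have
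$$|u|\lesssim N+N\,(r^2\gamma(r)N^4)^{1/6}.$$
Choose $R=R(t)\in(0,1]$ with $R^2\gamma(R)N^4=\gamma(1)$. For $r\le R$ we
have $|u|\lesssim N$, so this region contributes
$O(R\gamma(R)^{1/2}N^4)=O(N^2)$ to $\nu$. By H\"older and \eqref{gamma}, the
region $R\le r\le1$ contributes
$$\lesssim\mu^{2/3}\Big(\int_R^1\frac{dr}{r^2\gamma(r)^{1/2}}\Big)^{1/3}
\lesssim\mu^{2/3}\big(R\gamma(R)^{1/2}\big)^{-1/3}\lesssim N^2 .$$
Thus $\nu\lesssim N^2$.
\end{proof}

\section{Well-posedness}

We now assume \eqref{osgood} and prove Theorem \ref{main}(i). Any finite
energy solution on a compact interval extends to a global one, by attaching
Segal--Strauss solutions at the endpoints. So Proposition \ref{count} always
applies.

Lemma \ref{morawetz} shows that $rf(u)$ is integrable on $J\times(0,\infty)$.
Therefore the odd extension of $w$ obeys the usual Duhamel formula in one
dimension. The Duhamel term at $(t_0,r_0)$ is half the integral of the source
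over
$$\mathcal R:=\{(t,r):0\le t\le t_0,\ |t-t_*|\le r\le r_0+t_0-t\},
\qquad t_*:=t_0-r_0 .$$

\emph{Uniqueness.} Let $u,\tilde u$ have the same data, and let
$z:=w-\tilde w$. Then $z_{tt}-z_{rr}=-Wz$, where
$0\le W\lesssim g(u)u^4+g(\tilde u)\tilde u^4$. Hence there is
$\nu\in L^1_{loc}$ with
\begin{equation}\label{outer}
\int_\rho^\infty W(t,r)\ dr\le\nu(t)\sqrt{g(\rho^{-1/2})}
\quad\text{for all }\rho>0 .
\end{equation}
Also $W|z|\lesssim r^{-3/2}\gamma(r)\lesssim r^{-5/3}$ for $r\le1$. The
function $D(t):=\sup_{[0,t]\times(0,\infty)}|z|$ is continuous, because the
source is integrable, and $D(0)=0$. We split $\mathcal R$ at $r=D(t)^4$.
Since $r\geq|t-t_*|$ on $\mathcal R$, for small $t_0$ we get
$$D(t_0)\lesssim D(t_0)^{4/3}+\int_0^{t_0}\nu\,D\sqrt{g(D^{-2})}\ dt .$$
The first term on the right can be absorbed. The function
$D\sqrt{g(D^{-2})}$ is increasing for small $D$ by \eqref{slow}, and its
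reciprocal is not integrable at $0$ by \eqref{osgood}. Osgood's lemma gives
$D=0$ for small times. Uniqueness follows by continuation and time reversal.

\emph{Energy conservation and continuity.} By uniqueness, $u$ is the
Segal--Strauss solution issuing from its data at any time. So the energy is
constant. Each of the three terms of the energy is weakly lower
semicontinuous, and thus weak continuity in time upgrades to strong
continuity. Now let a sequence of data converge as in the theorem, with
solutions $u^j$. Compactness and uniqueness show that
$(u^j,u^j_t)(t_j)$ converges weakly to $(u,u_t)(t)$ whenever $t_j\to t$. The
same semicontinuity argument makes this convergence strong.

\emph{Regularity.} By finite speed of propagation we may take the data smooth
and compactly supported. Suppose that the classical solution has finite
maximal time $T_+$. It suffices to show that $u$ is bounded on $[0,T_+)$. We
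allow constants to depend on the solution, and put
$D(t):=2+\sup_{[0,t]\times(0,\infty)}|w_t|$.

Lemma \ref{morawetz} gives $\int_0^{T_+}w(t,r)^2\,dt\lesssim r^2$.
Interpolating this with the bound on $w_t$, we find that
$|u|\lesssim D^{1/3}r^{-1/3}$ for $r\le1$. Since
$|f(u)|\lesssim|u|^5+|u|^{11/2}$, the integral of $r|f(u)|$ along any
characteristic is $O(D^2)$. Hence $|u|\le\sup|w_r|\lesssim D^2$.

The function $z:=w_t$ solves $z_{tt}-z_{rr}=-Wz$ with $W=f'(u)$. This
potential obeys \eqref{outer}, and $W\lesssim D^9$. Split $\mathcal R$ at
$r=D(t)^{-10}$. On the inner part $W|z|\lesssim1/r$, which has integral
$O(1)$. Therefore
$$D(t_0)\lesssim1+\int_0^{t_0}\nu\,D\sqrt{g(D^5)}\ dt .$$
By \eqref{osgood} and Osgood's lemma, $D$ is bounded, and hence so is $u$.
This proves Theorem \ref{main}(i). \qed

\section{Two ordinary differential equations}

In this section and the next, all constants are absolute. Let $\phi$ solve
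$\phi''+\phi^5=0$ with $\phi(0)=1$ and $\phi'(0)=0$. It is even, and has a
half period $\ell$, so that $\phi(t+\ell)=-\phi(t)$.

A function $U(\tau)$ of $\tau=\sqrt{t^2-r^2}$ solves $\Box u=u^5$ exactly when
\begin{equation}\label{ode}
U''+\frac3\tau U'+U^5=0 .
\end{equation}
We need solutions which begin like $\phi$ and end like a free wave.

\begin{lemma}\label{profile}
There are a constant $C$ and arbitrarily large real $n$ for which the
solution of \eqref{ode} with $U(n)=1$, $U'(n)=0$ satisfies
\begin{gather}
|U|,|U'|\le1,\qquad|U(\tau)-c_n\tau^{-2}|\le n^C\tau^{-8}
\qquad(\tau\ge n),\label{late}\\
U(n+t)=\phi(t)+O(n^{-1/2})\qquad(0\le t\le2\log^2n),\label{early}
\end{gather}
for some $0<c_n\le n^C$.
\end{lemma}

\begin{proof}
For any solution, $\mathcal E:=\frac12U'^2+\frac16U^6$ obeys
\begin{equation}\label{poho}
\mathcal E'=-\frac3\tau U'^2,\qquad
(\tau^4\mathcal E+\tau^3UU')'=-\frac13\tau^3U^6 .
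\end{equation}
The first identity gives $|U|,|U'|\le1$. In action-angle variables for the
oscillator $\phi$, the friction term changes the action by $O(t/n)$ and the
angle by $O((1+t)^2/n)$ in time $t$. This gives \eqref{early}.

By iteration from $\tau=\infty$ there is a solution
$U_1=\tau^{-2}+O(\tau^{-8})$, with the corresponding expansion for $U_1'$. It
extends to $(0,\infty)$ by \eqref{poho}. For this solution the quantity
$\tau^4\mathcal E+\tau^3U_1U_1'$ decreases to $0$ at infinity, so it is
bounded below by a positive constant for $\tau\le1$. Put
$\mathcal N:=\tau\mathcal E^{1/3}$. Then
$\mathcal N^3+\mathcal N^2\gtrsim1/\tau$, and so
$\mathcal N\gtrsim\tau^{-1/3}$ for $\tau\le1$.

Equation \eqref{ode} is invariant under
$U\mapsto\lambda^{1/2}U(\lambda\,\cdot)$. If we rescale $U_1$ so that
$\mathcal E=1/6$ at a given small $\tau$, this point moves to a position
comparable to $\mathcal N$. There the friction is small, and the rescaled
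solution is close to a translate of $\phi$ over a full period. Hence $U_1$
has positive local maxima at arbitrarily small points $\tau_*$.

Take $\lambda:=U_1(\tau_*)^{-2}$, $n:=\tau_*/\lambda$ and
$U:=\lambda^{1/2}U_1(\lambda\,\cdot)$. Then
$n\sim\mathcal N(\tau_*)\gtrsim\tau_*^{-1/3}$, so that
$1/\lambda\lesssim n^4$. Now \eqref{late} follows with $c_n=\lambda^{-3/2}$.
For $\tau\le1/\lambda$ we simply use $|U|\le1$.
\end{proof}

Next we linearize about $\phi$. Put $Q(t):=5\phi(t)^4$, and let $\Gamma$ be
the smooth solution in the cone $0\le r\le t$ of
$$\Gamma_{tt}-\Gamma_{rr}+Q\Gamma=0,\qquad\Gamma(t,0)=0,\qquad
\Gamma(t,t)=-\frac12\int_0^tQ .$$
This is the part of the fundamental solution that lies inside the cone. Below,
$\|\cdot\|_2$ is the norm in $L^2([0,t],dr)$.

\begin{lemma}\label{hill}
There is $\kappa>0$ with the following properties.

\textup{(a)} If $\zeta$ is a continuous solution of
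$\zeta_{tt}-\zeta_{rr}+Q\zeta=G$ in the cone, with $\zeta(t,0)=0$, then
$$e^{-\kappa t}\|\zeta(t)\|_2\lesssim(1+t)^2\sup_{t'\le t}
\big(|\zeta(t',t')|+e^{-\kappa t'}\|G(t')\|_2\big).$$

\textup{(b)} If $t$ is a large multiple of $\ell$, then
$\|\Gamma(t)\|_2\gtrsim t^{-1/2}e^{\kappa t}$.
\end{lemma}

\begin{proof}
Consider Hill's equation $p''+(k^2+Q)p=0$, whose coefficient has period
$\ell$; see \cite{mw} for the basic theory. The function $\phi'$ is an
antiperiodic solution with $k=0$ and one zero per period. Thus $k^2=0$ is an
endpoint of the first finite instability interval.

By theorems of Borg \cite{borg} and Hochstadt \cite{hochstadt}, if at most
one finite instability interval is nonempty, then $Q''$ is a polynomial in
$Q$ of degree at most two. But $Q''=20\phi^2-40\phi^8$, which is not of this
form. So some later instability interval is nonempty, and it lies in $k^2>0$.
The Floquet growth exponent is continuous in $k\ge0$, and vanishes at $k=0$
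and as $k\to\infty$. It therefore attains a maximum $\kappa>0$ at some
$k_*>0$.

If $\mathcal M\in SL_2(\R)$ has eigenvalues $\omega^{\pm1}$, then
\begin{equation}\label{cheb}
\mathcal M^j=\frac{\omega^j-\omega^{-j}}{\omega-\omega^{-1}}\,\mathcal M
-\frac{\omega^{j-1}-\omega^{1-j}}{\omega-\omega^{-1}}\,I,
\end{equation}
interpreted as a limit when $\omega=\pm1$. In the norm $(1+k)|p|+|p'|$, the
propagator over times at most $\ell$ is bounded uniformly in $k$. Hence the
propagator from $t'$ to $t$ is $O((1+t-t')e^{\kappa(t-t')})$.

To prove (a), put $\zeta_0(t):=\zeta(t,t)$ and subtract from $\zeta$ the free
wave $\zeta_0(\frac{t+r}2)-\zeta_0(\frac{t-r}2)$. The remainder vanishes on
the characteristic $r=t$. Extended by zero, it solves an inhomogeneous
equation on $r>0$ with zero Cauchy data. Now apply the sine transform,
Duhamel's formula and Plancherel's theorem.

To prove (b), differentiate twice to check that
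$$p(t):=\sin k_*t+\int_0^t\Gamma(t,r)\sin k_*r\ dr$$
solves Hill's equation with $k=k_*$, $p(0)=0$ and $p'(0)=k_*$. This solution
extends to an odd function of $t$. If $p(\ell)=0$, then
$p(t+\ell)=\omega p(t)$ for a Floquet multiplier $\omega$, and oddness forces
$\omega^2=1$. This is impossible, since $\kappa>0$. So $p(\ell)\ne0$, and
\eqref{cheb} gives $|p(j\ell)|\gtrsim e^{\kappa j\ell}$ for $j\geq1$. The
claim follows by Cauchy--Schwarz.
\end{proof}

\section{Main argument: the amplifier}\label{amp}

We use the null coordinates $\alpha:=t-r$ and $\beta:=t+r$, in which
\eqref{oned} becomes $4w_{\alpha\beta}=-rf(u)$. Consider a region
$\{\alpha_0\le\alpha\le\beta,\ \beta_0\le\beta\le\beta_1\}$ with
$\alpha_0<\beta_0$. We prescribe two pieces of data:
\begin{itemize}
\item a \emph{state} $\sigma$, bounded and continuous on
$[\alpha_0,\beta_0)$, which is the value of $u$ on $\beta=\beta_0$;
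\item an \emph{input} $a\in L^\infty([\beta_0,\beta_1])$, which is the value
of $w_\beta$ on $\alpha=\alpha_0$.
\end{itemize}
Put $b(\alpha):=\frac12(\beta_0-\alpha)\sigma(\alpha)$ for $\alpha<\beta_0$,
and $b(\alpha):=0$ otherwise. For a bounded Lipschitz nonlinearity
$\tilde f$, the problem with $w=0$ on the axis reads
\begin{equation}\label{goursat}
w(\alpha,\beta)=b(\alpha)+\int_{\max(\alpha,\beta_0)}^\beta
\Big(a(\beta')-\frac14\int_{\alpha_0}^\alpha
(r\tilde f(u))(\alpha',\beta')\ d\alpha'\Big)d\beta' .
\end{equation}
After division by $r=(\beta-\alpha)/2$, the outer integral is bounded by
twice a supremum. So the right side defines a contraction for $u$ in the norm
$\sup e^{-K\alpha}|u|$, if $K$ is large. Thus there is a unique bounded
solution, and it depends Lipschitz continuously on $\sigma$, $a$ and
$\tilde f$ in the supremum norm. In this section we take
$$\tilde f(u)=f_*(u):=\max(-32,\min(u^5,32)).$$
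This function equals $u^5$ for $|u|\le2$ and has Lipschitz constant $80$.

Let $C_0$ be a large constant, and let $n$ be as in Lemma \ref{profile} and
large depending on $C_0$. Define
$$\delta:=n^{-C_0},\quad T:=n^{C_0^2},\quad L:=T^{20},\quad\eps:=1/L,\quad
S:=L^3,\quad\Lambda:=\frac{S+\eps}\eps=L^4+1 .$$
We work in
$$\Omega:=\{-\eps\le\alpha\le\beta,\ 0\le\beta\le S\}.$$
A path of states $(\sigma^\theta)_{0\le\theta\le1}$ on $[-\eps,0)$,
continuous in the supremum norm, is called \emph{admissible} if
\begin{equation}\label{adm}
\sup_{\theta,\alpha}|\sigma^\theta|\le\frac TL,\qquad
\int|b^1-b^0|\ d\alpha\le\frac T{L^6},\qquad
\Big|\int b^1-b^0\ d\alpha\Big|\ge\frac1{T^5L^6}.
\end{equation}

\begin{proposition}\label{step}
For every admissible path there are an input $a$ on $[0,S]$ with
$|a|\lesssim T$, and a number $\theta_*\in(0,1)$, with the following
properties. The solutions $u^\theta$ in $\Omega$ with state $\sigma^\theta$
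and input $a$ satisfy $|u^\theta|\le3/2$ for $0\le\theta\le\theta_*$.
Moreover, the rescaled final states
$$\tilde\sigma^\theta(\alpha):=\Lambda^{1/2}
u^{\theta\theta_*}(S+\Lambda\alpha,S),\qquad-\eps\le\alpha<0,\quad
0\le\theta\le1,$$
form an admissible path, with a factor of $2$ to spare in each inequality of
\eqref{adm}.
\end{proposition}

We write $X\lessapprox Y$ or $X=\tO(Y)$ if $|X|\le n^CY$ for a constant $C$
\emph{independent of $C_0$}. In particular $\log T\lessapprox1$. We always
write $z:=w^\theta-w^0$, so that
$$4z_{\alpha\beta}=-Wz,\qquad
W:=\frac{f_*(u^\theta)-f_*(u^0)}{u^\theta-u^0}\in[0,80],$$
with $W:=5(u^0)^4$ where $u^\theta=u^0$. Finally, we regard the function $U$
of Lemma \ref{profile} as a solution of $\Box u=u^5$ by setting
$$\tau:=\sqrt{(n+t)^2-r^2}=\sqrt{(n+\alpha)(n+\beta)} .$$

\subsection*{Step 1: the input for $\beta\le T$}
We choose the input so that $u^0=U$ exactly in the triangle
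$\mathcal T:=\{0\le\alpha\le\beta\le T\}$. To do this, define $u^0$ in the
strip $[-\eps,0]\times[0,T]$ by
\begin{equation}\label{side}
w^0(\alpha,\beta)=b^0(\alpha)+\frac\beta2U(0,\beta)
+\frac14\int_\alpha^0\int_0^\beta rf_*(u^0)\ d\beta'd\alpha' .
\end{equation}
This is a contraction for $u^0$ in $L^\infty$, since $\eps T$ is small. Set
$a(\beta):=w^0_\beta(-\eps,\beta)=O(T)$. Then $u^0$ solves \eqref{goursat}
for $\beta\le T$.

For any $\theta$, put $d:=\|b^\theta-b^0\|_{L^1}$. By \eqref{adm},
$d\le TL^{-3}$. In the strip we have
$$z(\alpha,\beta)=z(\alpha,0)-\frac14\int_{-\eps}^\alpha\int_0^\beta Wz .$$
Hence $\|z(\cdot,\beta)\|_{L^1(-\eps,0)}\le2d$ and
$|z(\alpha,\beta)-z(\alpha,0)|\le40\beta d$. Together with \eqref{side} and
\eqref{adm}, this gives
\begin{equation}\label{strip}
u^\theta=\frac\beta{\beta-\alpha}U(0,\beta)+O(T/L),\qquad|z|\le1/L
\qquad\text{in the strip.}
\end{equation}
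On the ray $\alpha=0$ we have $z(0,0)=0$ and
\begin{equation}\label{kick}
z_\beta(0,\beta)=-\frac14\int_{-\eps}^0Wz\ d\alpha,\qquad
|z_\beta(0,\beta)|\le L^{-2}.
\end{equation}

Now take $\theta=1$ and $m:=\int b^1-b^0$, so that $d\le T^6|m|$ by
\eqref{adm}. In the strip, \eqref{strip} gives
$W=5U(0,\beta)^4+O(T/L+\eps/(\eps+\beta))$. Also
$\int_{-\eps}^0z\,d\alpha=m+O(dT/L)$. Integrating \eqref{kick}, with a total
error of $O(dT^2/L)$, we obtain
\begin{equation}\label{source}
z(0,\beta)=-\frac m4\int_0^\beta5U(0,\beta')^4\ d\beta'+O(|m|/n)
\qquad(0\le\beta\le T).
\end{equation}
Thus the previous scale acts on $\mathcal T$ like a point source of strength
$m$.

\subsection*{Step 2: the perturbation grows}
On $\mathcal T$ we use the coordinates $\xi:=\log(n+\alpha)$ and
$\eta:=\log(n+\beta)$. In these coordinates $\mathcal T$ is a triangle
$\xi_0\le\xi\le\eta\le\eta_1$ with $1\le\eta_1-\xi_0\lessapprox1$. We have
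$z\in C^1(\mathcal T)$ and
\begin{equation}\label{derivs}
\begin{split}
z_\eta(\xi,\eta)&=z_\eta(\xi_0,\eta)
-\frac14\int_{\xi_0}^\xi\tau^2Wz\ d\xi',\\
z_\xi(\xi,\eta)&=-z_\eta(\xi,\xi)-\frac14\int_\xi^\eta\tau^2Wz\ d\eta'.
\end{split}
\end{equation}
By \eqref{kick}, $|z_\eta(\xi_0,\eta)|\le1/L$. The quantity
$$D(\theta):=\sup_{\mathcal T}\,(|z_\xi|+|z_\eta|)$$
is continuous in $\theta$ by \eqref{kick} and \eqref{derivs}, and $D(0)=0$.
If $D(\theta)\le\delta$, then $|z|\le\delta(\eta-\xi)$, and therefore
\begin{equation}\label{close}
|u^\theta-U|\le\frac{2\delta}n,\qquad
|u^\theta-U|\lessapprox\frac\delta{n+\beta}\qquad\text{in }\mathcal T .
\end{equation}

We claim that $D(1)>\delta$. Suppose not, and take $\theta=1$. Let $t_1$ be a
multiple of $\ell$ in $[\frac12\log^2n,\log^2n]$. In the cone
$r\le t\le t_1$ we have $\tau=n+t+O(t^2/n)$. So \eqref{early} and
\eqref{close} give $W=Q+O(n^{-1/2})$ there. By \eqref{source}, the function
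$\zeta:=z-m\Gamma$ is $O(|m|n^{-1/2}\log^2n)$ on $r=t$. It solves
$$\zeta_{tt}-\zeta_{rr}+Q\zeta=O(n^{-1/2})(\zeta+m\Gamma).$$
Lemma \ref{hill}(a) gives
$\|\Gamma(t)\|_2\lesssim(1+t)^3e^{\kappa t}$. Applying the same lemma to
$\zeta$, and absorbing the term in $\zeta$ on the right, we get
$$\sup_{t\le t_1}e^{-\kappa t}\|\zeta(t)\|_2\le n^{-1/3}|m| .$$
By Lemma \ref{hill}(b), it follows that
$\|z(t_1)\|_2\gtrsim|m|e^{\kappa t_1}/\log n$. Since $|m|\ge n^{-125C_0^2}$
and $t_1\geq\frac12\log^2n$, this contradicts $|z|\le\delta(\eta-\xi)$ when
$n$ is large.

We let $\theta_*\in(0,1)$ be the first parameter with $D(\theta_*)=\delta$.
Then \eqref{close} holds for all $\theta\le\theta_*$.

\subsection*{Step 3: the perturbation escapes}
Take $\theta=\theta_*$. Put $s:=(\xi+\eta)/2=\log\tau$,
$\varrho:=(\eta-\xi)/2$ and $q(s):=5\tau^2U^4$. From \eqref{late} and
\eqref{close} we obtain
\begin{equation}\label{q}
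|q|+|q'|\lessapprox1,\qquad\tau^2W=q+\tO(\delta),\qquad
\tau^2W\lessapprox(n+\beta)^{-2}.
\end{equation}
In particular $z_{ss}-z_{\varrho\varrho}+q(s)z=\tO(\delta^2)$.

Since $D(\theta_*)=\delta$, \eqref{derivs} shows that
$\sup_{\mathcal T}|z|\gtrapprox\delta$. As $z$ is $O(\delta)$-Lipschitz, we
get $\iint_{\mathcal T}z^2\,ds\,d\varrho\gtrapprox\delta^2$. As $z$ vanishes
at $\varrho=0$, Poincar\'e's inequality then gives
\begin{equation}\label{bulk}
\iint_{\mathcal T}z_\varrho^2\ ds\,d\varrho\gtrapprox\delta^2 .
\end{equation}
Because $q$ does not depend on $\varrho$, we have the virial identity
\begin{multline*}
(z_{ss}-z_{\varrho\varrho}+qz)\Big(\varrho z_\varrho+\frac z2\Big)\\
=z_\varrho^2+\partial_s\Big[z_s\Big(\varrho z_\varrho+\frac z2\Big)\Big]
-\frac12\partial_\varrho\big[\varrho(z_s^2+z_\varrho^2-qz^2)+zz_\varrho\big].
\end{multline*}
Integrate this over $\mathcal T$. The left side contributes $\tO(\delta^3)$,
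and there is no flux through $\varrho=0$. The flux through each
characteristic side is quadratic in $z$ and its tangential derivative, with
coefficients $\tO(1)$. So the side $\xi=\xi_0$ contributes $\tO(L^{-2})$, and
the side $\eta=\eta_1$ contributes $\tO(\sup_\xi|z_\xi(\xi,\eta_1)|^2)$. If
$C_0$ is large, \eqref{bulk} forces
$$\sup_\xi|z_\xi(\xi,\eta_1)|\gtrapprox\delta .$$

Replacing $\tau^2W$ by $q$ in \eqref{derivs}, we see that
$z_\xi(\cdot,\eta_1)$ differs by $\tO(\delta^2)$ from a function with
Lipschitz constant $\tO(\delta)$. Hence, on some interval of length
$\gtrapprox1$, it has constant sign and size $\gtrapprox\delta$. Consequently
\begin{equation}\label{out}
\int z(\xi,\eta_1)^2\ d\xi\gtrapprox\delta^2 .
\end{equation}

We now record what we know on the ray $\beta=T$. Put
$B_\theta(\alpha):=w^\theta(\alpha,T)$ for $-\eps\le\alpha\le T$, extended by
zero to $\alpha>T$. Put $Y:=B_{\theta_*}-B_0$ and $x:=n+\alpha$. For
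$\theta\le\theta_*$ and $-\eps\le\alpha\le T$ we have
\begin{equation}\label{ray}
|B_\theta|\lessapprox\frac{T-\alpha}T,\qquad
xB_0=\frac{c_n}2+\tO(x/T),\qquad|Y|\lessapprox x^{-2}.
\end{equation}
For $\alpha\ge0$, the first two bounds follow from \eqref{late} and
\eqref{close}. For the third, \eqref{derivs} and the last bound in \eqref{q}
give $|z_\xi(\xi,\eta_1)|\lessapprox x^{-2}$, and we integrate this from
$\xi=\eta_1$, where $z=0$. For $\alpha<0$ all three bounds follow from
\eqref{strip}.

By \eqref{out} we have $\int xY^2\,d\alpha\gtrapprox\delta^2$. Combining this
with \eqref{ray} yields
\begin{equation}\label{moments}
\int x(B_{\theta_*}^2-B_0^2)\ d\alpha-c_n\int Y\ d\alpha
=\int xY^2\ d\alpha+\tO(1/T)\gtrapprox\delta^2 .
\end{equation}

\subsection*{Step 4: the input for $\beta\ge T$}
It remains to turn \eqref{moments} into a lower bound for the mean of $z$ on
the ray $\beta=S$. Fix nonzero smooth functions $H_1,H_2\ge0$, supported in
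$[2,3]$ and $[4,5]$ respectively. On $[T,S]$ we take $a=h'$, where
$$h(\beta)=jH_i(\beta/T),\qquad i\in\{1,2\},\quad j\in\{0,1,2,3,4\}.$$
We shall show that one of these choices works.

Restart \eqref{goursat} at $\beta_0=T$. Its linear part is
$\bar w^\theta:=B_\theta(\alpha)+h(\beta)-h(\alpha)$. By \eqref{ray}, the
function $\bar u^\theta:=\bar w^\theta/r$ is $\tO(1/\beta)$ for
$\theta\le\theta_*$. If $|u|\le K/\beta$, then the nonlinear term in
\eqref{goursat}, divided by $r$, is $O(K^5T^{-2}/\beta)$. So Picard iteration
gives
\begin{equation}\label{weak}
|u^\theta|\lessapprox1/\beta,\qquad
|u^\theta-\bar u^\theta|\lessapprox T^{-2}/\beta\qquad(T\le\beta\le S).
\end{equation}

Take $\theta=\theta_*$, and let $\bar W$ be the difference quotient formed
from $\bar u^{\theta_*}$ and $\bar u^0$. Then
$W,\bar W\lessapprox\beta^{-4}$ and
$|W-\bar W|\lessapprox T^{-2}\beta^{-4}$. Also
$$z(\alpha,\beta)=Y(\alpha)-\frac14\int_{\max(\alpha,T)}^\beta
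\int_{-\eps}^\alpha Wz .$$
The last term is
$\tO(\max(\alpha,T)^{-3}\sup_{\beta'}\|z(\cdot,\beta')\|_{L^1})$. Since
$\|Y\|_{L^1}\lessapprox1$, it follows that
\begin{equation}\label{lone}
\|z(\cdot,\beta)\|_{L^1}\lessapprox1,\qquad
\|z(\cdot,\beta)-Y\|_{L^1}\lessapprox T^{-2}.
\end{equation}
By Fubini's theorem, $m':=\int_{-\eps}^Sz(\alpha,S)\,d\alpha$ is given by
$$m'=\int Y-\frac14\int_T^S\int_{-\eps}^\beta(\beta-\alpha)Wz\ d\alpha\,d\beta .$$
Replacing $Wz$ by $\bar WY$ costs $\tO(T^{-4})$. Thus
\begin{multline}\label{born}
m'=\int Y-4\int_T^S\int_{-\eps}^T
\frac{(B_{\theta_*}(\alpha)+h(\beta))^5-(B_0(\alpha)+h(\beta))^5}
{(\beta-\alpha)^3}\ d\alpha\,d\beta\\+\tO(T^{-4}),
\end{multline}
and the double integral here is $\tO(T^{-2})$.

Suppose that $|m'|<T^{-4}$ for every choice of $h$. Then
$\int Y=\tO(T^{-2})$. For fixed $i$, the main term in \eqref{born} is a
polynomial in $j$ of degree at most four, and it is $\tO(T^{-4})$ at five
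points. Its cubic coefficient is therefore $\tO(T^{-4})$:
$$\int_{-\eps}^T(B_{\theta_*}^2-B_0^2)(\alpha)
\int\frac{H_i(\beta/T)^3}{(\beta-\alpha)^3}\ d\beta\,d\alpha=\tO(T^{-4}).$$
Expand
$(\beta-\alpha)^{-3}=\beta^{-3}+3\alpha\beta^{-4}+O(\alpha^2T^{-5})$, and
note that $|B_{\theta_*}^2-B_0^2|\lessapprox x^{-3}$ by \eqref{ray}. With
$M_l:=\int\alpha^l(B_{\theta_*}^2-B_0^2)\,d\alpha$, we obtain
$$M_0\int\frac{H_i(v)^3}{v^3}\ dv
+\frac{3M_1}T\int\frac{H_i(v)^3}{v^4}\ dv=\tO(T^{-2}),\qquad i=1,2 .$$
The ratio of the first integral to the second lies in $[2,3]$ for $i=1$, and
in $[4,5]$ for $i=2$. Hence $M_0=\tO(T^{-2})$ and $M_1=\tO(T^{-1})$. The left
side of \eqref{moments} equals $nM_0+M_1-c_n\int Y$, so it is $\tO(1/T)$.
This contradicts \eqref{moments} when $C_0$ is large.

We may therefore fix $h$ with $|m'|\ge T^{-4}$. The bound $|u^\theta|\le3/2$
follows from \eqref{strip}, \eqref{close} and \eqref{weak}. The rescaling
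multiplies $u$ by $\Lambda^{1/2}\sim L^2$, and multiplies $\int w\,d\alpha$
by $\Lambda^{-3/2}\sim L^{-6}$. So \eqref{weak} and \eqref{lone} give
$$|\tilde\sigma^\theta|\lessapprox L^{-1},\qquad
\int|\tilde b^1-\tilde b^0|\lessapprox L^{-6},\qquad
\Big|\int\tilde b^1-\tilde b^0\Big|\gtrsim T^{-4}L^{-6}.$$
This is \eqref{adm} with room to spare, and Proposition \ref{step} is proved.
\qed

\section{Non-uniqueness}

We now assume that \eqref{osgood} fails and prove Theorem \ref{main}(ii). Fix
the parameters of Section \ref{amp}. From now on, constants may depend on
them and on $g$.

\emph{The scales.} Put $\lambda_k:=\Lambda^{-k}$, and define $A_k>0$ by
$\lambda_k^2A_k^4g(A_k)=1$. By \eqref{slow},
$A_k/A_{k-1}\to\Lambda^{1/2}$. Since \eqref{osgood} fails,
\begin{equation}\label{sum}
\sum_k\lambda_kA_k^2=\sum_kg(A_k)^{-1/2}<\infty .
\end{equation}
The change of variables $t=\lambda_k(t'+\eps)$, $r=\lambda_kr'$, $u=A_ku'$
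identifies $\Omega$ with
$$\Omega_k:=\{0\le\alpha\le\beta,\ \eps\lambda_k\le\beta\le\eps\lambda_{k-1}\}.$$
It turns \eqref{nlw} into the equation with nonlinearity
$u^5g(A_ku)/g(A_k)$. Truncated at $|u|=2$, these nonlinearities converge
uniformly to $f_*$. The final state of $\Omega_k$, written in the variables
of $\Omega_{k-1}$, is the rescaled state of Proposition \ref{step} with the
factor $\Lambda^{1/2}$ replaced by $A_k/A_{k-1}$.

Solutions of \eqref{goursat} depend Lipschitz continuously on the
nonlinearity, and Proposition \ref{step} has room to spare. So the following
holds for all $k\ge k_0$, if $k_0$ is large. Given an admissible path of
initial states for $\Omega_k$, there are an input of size $O(A_k)$ and a
subpath along which the solutions of \eqref{nlw} exist in $\Omega_k$, obey
$|u|\le2A_k$, and have final states that form an admissible path for
$\Omega_{k-1}$.

\emph{Solutions inside the cone.} Let $K>k_0$ and
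$\beta_*:=\eps\lambda_{k_0-1}$. Start in $\Omega_K$ with the admissible path
of constant states $\sigma^\theta=4\theta L^{-4}$, and iterate down to
$k=k_0$. We obtain a continuous family of solutions on
$\{0\le\alpha\le\beta,\ \eps\lambda_K\le\beta\le\beta_*\}$, all with the same
input $a_K$. By \eqref{adm} and the intermediate value theorem, the quantity
\begin{equation}\label{label}
\int_0^{\beta_*}w(\alpha,\beta_*)\ d\alpha
\end{equation}
ranges over an interval whose length is bounded below independently of $K$.

Define $A(x):=A_k$ for $\eps\lambda_k\le x<\eps\lambda_{k-1}$. This function
is nonincreasing, and $A\in L^2(0,\beta_*)$ by \eqref{sum}. On $\Omega_k$ we
have $r|f(u)|\lesssim A_k/\lambda_k$. Differentiating \eqref{goursat} and
summing a geometric series, we get
\begin{equation}\label{bounds}
|u|+|w_\beta|\lesssim A(\beta),\qquad|w_\alpha|\lesssim A(\alpha),\qquad
r^2F(u)\lesssim A(\beta)^2,
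\end{equation}
uniformly in $K$ and in the parameter of the family.

Pass to a subsequence of $K$ along which $a_K$ converges weakly, on compact
subsets of $(0,\beta_*]$, to some $a$. We may also assume that the ranges of
\eqref{label} contain a common nondegenerate interval $J$. For each element
of $J$, choose for every $K$ a solution on which \eqref{label} takes that
value. By \eqref{bounds} and the Arzel\`a--Ascoli theorem, a further
subsequence converges. The limit solves \eqref{nlw} in
$\{0\le\alpha\le\beta,\ 0<\beta\le\beta_*\}$, obeys \eqref{bounds}, and has
the chosen value of \eqref{label}. All of these limits have the same trace
$$w(0,\beta)=\int_0^\beta a$$
on the cone $r=t$. Put $t_0:=\beta_*/2$. No two of the limits agree on
$\{r\le t\le t_0\}$. Otherwise they would agree on the ray $\beta=t_0$, and
then everywhere by uniqueness for \eqref{goursat}.

\emph{The solution outside the cone.} At time $t_0$ and for $r\ge t_0$,
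prescribe $w_t=0$, and let $w$ pass linearly from its value on the cone to
$0$ at $r=2t_0$, vanishing thereafter. Solve \eqref{oned} backwards in
$\{0<t\le t_0,\ r\ge t\}$, with these Cauchy data and the common trace on
$r=t$. For $t$ bounded away from zero this region avoids the axis. So
iteration in d'Alembert's formula gives a solution for as long as $w$ stays
bounded.

The energy in $\{r\ge t\}$ at time $t$ equals its value at time $t_0$ plus
the flux through the cone between these times. The flux density is
$2w_\beta^2+r^2F(u)\lesssim A(2t)^2$. Hence the energy is
$O(\int_0^{\beta_*}A^2)$, the function $w$ stays bounded, and the solution
exists for all $t>0$. It is supported in $r\le3t_0$ and obeys
$|u|\lesssim r^{-1/2}$.

Attach this exterior solution to each of the interior ones. Since $w$ is
continuous across the characteristic $r=t$, we obtain solutions of
\eqref{nlw} on $(0,t_0]\times\R^3$. They are bounded for $t$ away from zero,
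and so they are strong there.

Finally we let $t\to0$. For each $\rho>0$, the transport equations for
$w_t\pm w_r$ show that the solutions converge in the energy norm on
$\{r\ge\rho\}$, to a common limit. No energy concentrates at the origin.
Indeed, by \eqref{bounds} the energy in $\{r\le t\}$ is $O(\int_0^tA^2)$. For
$t\le t_1\le t_0$, the energy in $\{t\le r\le\rho\}$ is at most the flux
through the cone up to time $t_1$, plus the energy in
$\{t_1\le r\le t_1+\rho\}$ at time $t_1$. This is small if we take first
$t_1$ and then $\rho$ small.

All of our solutions therefore extend to strong solutions on $[0,t_0]$ with
the same compactly supported data. Their energy is
$O(\sum_{k\ge k_0}g(A_k)^{-1/2})$, which tends to zero as $k_0\to\infty$.
This completes the proof of Theorem \ref{main}. \qed

\begin{thebibliography}{99}

\bibitem{abc} D. Albritton, E. Bru\'e, M. Colombo, \emph{Non-uniqueness of
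Leray solutions of the forced Navier--Stokes equations}, Ann. of Math.
\textbf{196} (2022), 415--455.

\bibitem{borg} G. Borg, \emph{Eine Umkehrung der Sturm--Liouvilleschen
Eigenwertaufgabe}, Acta Math. \textbf{78} (1946), 1--96.

\bibitem{bd} A. Bulut, B. Dodson, \emph{Global well-posedness for the
logarithmically energy-supercritical nonlinear wave equation with partial
symmetry}, arXiv:1807.06585.

\bibitem{cip} M. Cadiot, A. D. Ionescu, S. Palasek, \emph{Finite-time blow-up
for the real-valued defocusing energy-supercritical NLW}, arXiv:2610.06678.

\bibitem{cct} M. Christ, J. Colliander, T. Tao, \emph{Ill-posedness for
nonlinear Schr\"odinger and wave equations}, arXiv:math/0311048.

\bibitem{ch} M. Colombo, S. Haffter, \emph{Global regularity for the
nonlinear wave equation with slightly supercritical power}, Anal. PDE
\textbf{16} (2023), 613--642.

\bibitem{gsv} J. Ginibre, A. Soffer, G. Velo, \emph{The global Cauchy problem
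for the critical nonlinear wave equation}, J. Funct. Anal. \textbf{110}
(1992), 96--130.

\bibitem{grillakis} M. Grillakis, \emph{Regularity and asymptotic behaviour
of the wave equation with a critical nonlinearity}, Ann. of Math.
\textbf{132} (1990), 485--509.

\bibitem{hochstadt} H. Hochstadt, \emph{On the determination of a Hill's
equation from its spectrum}, Arch. Rational Mech. Anal. \textbf{19} (1965),
353--362.

\bibitem{imm} S. Ibrahim, M. Majdoub, N. Masmoudi, \emph{Well- and
ill-posedness issues for energy supercritical waves}, Anal. PDE \textbf{4}
(2011), 341--367.

\bibitem{js} H. Jia, V. \v Sver\'ak, \emph{Are the incompressible 3d
Navier--Stokes equations locally ill-posed in the natural energy space?},
J. Funct. Anal. \textbf{268} (2015), 3734--3766.

\bibitem{km} S. Klainerman, M. Machedon, \emph{Space-time estimates for null
forms and the local existence theorem}, Comm. Pure Appl. Math. \textbf{46}
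(1993), 1221--1268.

\bibitem{lebeau} G. Lebeau, \emph{Perte de r\'egularit\'e pour les
\'equations d'ondes sur-critiques}, Bull. Soc. Math. France \textbf{133}
(2005), 145--157.

\bibitem{mw} W. Magnus, S. Winkler, \emph{Hill's Equation}, Interscience,
1966.

\bibitem{mp} N. Masmoudi, F. Planchon, \emph{On uniqueness for the critical
wave equation}, Comm. Partial Differential Equations \textbf{31} (2006),
1099--1107.

\bibitem{qz} P. Qu, M. Zhang, \emph{Sharp non-uniqueness of weak solutions to
the semilinear wave equation}, arXiv:2609.15442.

\bibitem{roy} T. Roy, \emph{Global existence of smooth solutions of a 3D
log-log energy-supercritical wave equation}, Anal. PDE \textbf{2} (2009),
261--280.

\bibitem{segal} I. E. Segal, \emph{The global Cauchy problem for a
relativistic scalar field with power interaction}, Bull. Soc. Math. France
\textbf{91} (1963), 129--135.

\bibitem{swz} F. Shao, D. Wei, Z. Zhang, \emph{On blow-up for the
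supercritical defocusing nonlinear scalar wave equation}, arXiv:2610.19757.

\bibitem{ss} J. Shatah, M. Struwe, \emph{Geometric Wave Equations}, Courant
Lecture Notes in Mathematics \textbf{2}, 1998.

\bibitem{shih} H.-W. Shih, \emph{Some results on scattering for
log-subcritical and log-supercritical nonlinear wave equations}, Anal. PDE
\textbf{6} (2013), 1--24.

\bibitem{strauss} W. A. Strauss, \emph{On weak solutions of semi-linear
hyperbolic equations}, An. Acad. Brasil. Ci. \textbf{42} (1970), 645--651.

\bibitem{struwe} M. Struwe, \emph{Globally regular solutions to the $u^5$
Klein--Gordon equation}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. \textbf{15}
(1988), 495--513.

\bibitem{struwe-unique} M. Struwe, \emph{On uniqueness and stability for
supercritical nonlinear wave and Schr\"odinger equations}, Int. Math. Res.
Not. (2006), Art. ID 76737.

\bibitem{tao} T. Tao, \emph{Global regularity for a logarithmically
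supercritical defocusing nonlinear wave equation for spherically symmetric
data}, J. Hyperbolic Differ. Equ. \textbf{4} (2007), 259--265.

\bibitem{tao-blowup} T. Tao, \emph{Finite-time blowup for a supercritical
defocusing nonlinear wave system}, Anal. PDE \textbf{9} (2016), 1999--2030.

\bibitem{vishik} M. Vishik, \emph{Instability and non-uniqueness in the
Cauchy problem for the Euler equations of an ideal incompressible fluid.
Part I}, arXiv:1805.09426.

\bibitem{yudovich} V. I. Yudovich, \emph{Uniqueness theorem for the basic
nonstationary problem in the dynamics of an ideal incompressible fluid},
Math. Res. Lett. \textbf{2} (1995), 27--38.

\end{thebibliography}
\end{document}
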